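\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem*{thm*}{Theorem}
\newtheorem*{ques*}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{rem*}{Remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\Bad{\mathrm{Bad}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\supp{\operatorname{supp}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\hgt{\operatorname{ht}}
\def\tr{\operatorname{tr}}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\bb{\mathbf{b}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cE{\mathcal{E}}

\begin{document}
\title{The Fourier dimension of badly approximable matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
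Hambrook and Yu showed that the badly approximable vectors in $\RR^n$ have Fourier dimension at most $2n/(n+1)$, and left the true value open. We prove that the set of badly approximable $m\times n$ matrices has Fourier dimension exactly $2mn/(m+n)$ whenever $|m-n|\geq 10(m+n)^{2/3}$. This condition holds for a set of pairs $(m,n)$ of density one. For the remaining pairs we prove the same formula asymptotically as $m+n\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how fast the Fourier transform of a measure on the badly approximable matrices can decay. We begin with the two usual ways of measuring such decay.

\begin{defn*}
The Fourier dimension $\dim_F E$ of a Borel set $E\subset\RR^l$ is the supremum of those $s\in[0,l]$ for which some probability measure with $\mu(E)=1$ satisfies $|\widehat\mu(\xi)|\ll|\xi|^{-s/2}$. If $\mu$ is required to be supported on a compact subset of $E$, we get the compact Fourier dimension $\dim_{FC}E$.
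\end{defn*}

\begin{rem*}
This terminology is that of \cite{EPS}. The first notion is used in \cite{HLW,TZ} and the second in \cite{HY}. Always $\dim_{FC}E\le\dim_FE\le\dim_HE$, and $E$ is called a Salem set if $\dim_FE=\dim_HE$.
\end{rem*}

For well approximable sets both dimensions are known. Kaufman \cite{K81} treated numbers, Hambrook and Yu \cite{HY} treated matrices, and He, Li and Wang \cite{HLW} recently found $\dim_F$ for sets of exact approximation order above the Dirichlet exponent. The measures in these works are built along a very sparse sequence of scales. That is impossible for the next set, which imposes a condition at every scale.

\begin{defn*}
For $c>0$ let $\Bad(m,n;c)$ be the set of real $m\times n$ matrices $x$ such that
\[
|xq-p|\geq c|q|^{-n/m}\quad\text{for all }p\in\ZZ^m,\ q\in\ZZ^n\setminus\{0\}.
\]
The set of badly approximable matrices is $\Bad(m,n)=\bigcup_{c>0}\Bad(m,n;c)$.
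\end{defn*}

This set has full Hausdorff dimension \cite{S69}. Kaufman \cite{K80} used continued fractions to show that $\dim_{FC}\Bad(1,1)>0$; see also \cite{QR,JS}. In higher dimensions there is an upper bound.

\begin{thm*}[Hambrook--Yu]
For every $n\ge1$ we have $\dim_{FC}\Bad(n,1)\le 2n/(n+1)$.
\end{thm*}

The journal version of \cite{HY} also shows that $\Bad(m,n)$ is not Salem when $mn>1$. We have not found in the literature a positive lower bound when $mn>1$, or an exact value for any pair $(m,n)$.

\begin{ques*}
What is the Fourier dimension of $\Bad(m,n)$?
\end{ques*}

We answer this for almost all pairs.

\begin{thm}\label{main}
For all $m,n\geq1$ we have $\dim_F\Bad(m,n)\le 2mn/(m+n)$. If
\begin{equation}\label{hyp}
|m-n|\geq10(m+n)^{2/3},
\end{equation}
then
\[
\dim_F\Bad(m,n)=\frac{2mn}{m+n}.
\]
\end{thm}

Only $O(D^{5/3})$ of the pairs with $m+n\le D$ fail \eqref{hyp}. In particular the badly approximable vectors in $\RR^n$ have Fourier dimension $2n/(n+1)$ for all large $n$. Our second result covers all pairs and both notions of dimension.

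\begin{thm}\label{compact}
With an absolute implied constant,
\[
\dim_{FC}\Bad(m,n)=\frac{2mn}{m+n}\Big(1+O\big((m+n)^{-1/3}\big)\Big),
\]
and the same holds for $\dim_F$. Under \eqref{hyp} we have
\[
\dim_{FC}\Bad(m,n)\geq\frac{2mn}{m+n}-\frac{2\min(m,n)}{m+n}.
\]
\end{thm}

\begin{rem}
We have not optimised the constant in \eqref{hyp}, which forces $m+n>1000$. We do not determine the exact value for small or nearly square matrices, nor the exact value of $\dim_{FC}$. The question whether $\Bad(1,1)$ is Salem remains open.
\end{rem}

\begin{rem}
The proof has four steps. We first build a measure of nearly full dimension from independent ``digits'' in $\SL_{m+n}(\ZZ)$. As in Kaufman's method \cite{K80}, Cauchy--Schwarz then separates the early digits from the late ones, and a lattice point count gives the optimal decay except near rational frequencies of rank one. Near those frequencies we use a spectral gap to dominate the troublesome part of the measure by an explicit positive function. That part can then be cancelled by adding mass, and the added mass is finally moved onto $\Bad(m,n)$.
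\end{rem}

\section{Notations and Preliminaries}

Let $M$ be the space of real $m\times n$ matrices, with $\langle\xi,x\rangle=\tr(\xi^Tx)$. Norms are Euclidean and $e(t)=e^{2\pi it}$. Transposition maps $\Bad(m,n)$ onto $\Bad(n,m)$ \cite[Chapter V]{C57}, so we assume $n\ge m$. Put
\[
D=m+n,\qquad d=n-m,\qquad \alpha=d/D,\qquad k=mn/D.
\]
Then $2k=m(1+\alpha)=n(1-\alpha)$, and \eqref{hyp} says that $d\alpha^2\ge1000$.

Let $G=\SL_D(\RR)$ and $\Gamma=\SL_D(\ZZ)$. A block matrix $g=\left(\begin{smallmatrix}A&B\\C&E\end{smallmatrix}\right)$ acts by $gy=(Ay+B)(Cy+E)^{-1}$. We write
\[
u_x=\begin{pmatrix}I&x\\0&I\end{pmatrix},\qquad a_R=\begin{pmatrix}R^{n/D}I&0\\0&R^{-m/D}I\end{pmatrix},
\]
so that $a_Ru_xa_R^{-1}=u_{Rx}$. By Dani's correspondence \cite{D}, a set of matrices $x$ lies in some $\Bad(m,n;c)$ exactly when the lattices $a_Ru_{-x}\ZZ^D$, $R\ge1$, lie in one compact set. We use three further known facts.

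\begin{itemize}
\item[(F1)] If $K\subset\RR^D$ is a symmetric convex body with successive minima $\lambda_i$ and polar body $K^\circ$, then
$\#(K\cap\ZZ^D)\asymp\prod_i\max(1,\lambda_i^{-1})\asymp\vol(K)\,\#(K^\circ\cap\ZZ^D)$.
This follows from the theorems of Minkowski and Mahler \cite[Chapter VIII]{C59}.
\item[(F2)] For $1\le j<D$ there are $O(h^D)$ primitive sublattices of $\ZZ^D$ of rank $j$ and covolume at most $h$ \cite{S68}.
\item[(F3)] Let $\pi$ be a unitary representation of $\SL_l(\RR)$, $l\ge3$, with no non-zero invariant vector. Its restriction to a coordinate block $\SL_2(\RR)$ is tempered. In particular, every eigenvector $\phi$ of $\SO(2)$ satisfies $|\langle\pi\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)\phi,\phi\rangle|\ll(1+|t|)^{-1/2}\|\phi\|^2$ \cite[Chapter V, \S3]{HT}.
\end{itemize}

The main results rest on the next three theorems, which are proved in Sections \ref{s5}--\ref{s7}. The first replaces continued fractions.

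\begin{thm}\label{measure}
Let $0<\delta<1$. There is a compactly supported probability measure $\mu$ on some $\Bad(m,n;c)$, with $\mu(B(x,r))\ll r^{mn-\delta}$, that decomposes for every $R=4^{j^2}$, $j\ge1$, as
\[
\mu=\sum_{\gamma\in\Gamma_R}p_\gamma\,(g_\gamma)_*\nu,\qquad g_\gamma=\gamma\omega^{-1},\qquad R^{-mn-\delta}\ll p_\gamma\ll R^{-mn+\delta}.
\]
Here $\Gamma_R\subset\Gamma$ is finite, $\omega=\omega_R$ lies in a fixed compact subset of $G$, and $\nu=\nu_R$ is a probability measure on $\{|y|\le1\}$. Moreover, for $\gamma\in\Gamma_R$ and $|y|\le2$,
\begin{equation}\label{cocycle}
g_\gamma u_y=u_{g_\gamma y}\,a_R^{-1}P,\qquad P=\begin{pmatrix}A&0\\C&E\end{pmatrix},\qquad|P-I|\le\tfrac12 .
\end{equation}
\end{thm}

Write $E=E_\gamma(y)$ and $c_\gamma(y)=E^{-1}C$, and let $\gamma_\flat$ be the last $n$ rows of $\gamma$. Then \eqref{cocycle} gives
\begin{equation}\label{local}
g_\gamma(y+z)=g_\gamma y+R^{-1}Az(Cz+E)^{-1},\qquad
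E_\gamma(y)=R^{-m/D}\gamma_\flat\,\omega^{-1}\binom yI=E_\gamma(0)+Cy.
\end{equation}
We record four more consequences.
\begin{itemize}
\item[(a)] A point $x$ has $O(1)$ representations $x=g_\gamma y$ with $|y|\le2$, since $a_Ru_{-x}\gamma=Pu_{-y}\omega$ is bounded.
\item[(b)] A ball of radius $1/R$ contains $c_\gamma(0)$ for $O(1)$ elements $\gamma$, since for two such elements $\gamma'\gamma^{-1}=u_{x'}a_R^{-1}P'P^{-1}a_Ru_{-x}$ is bounded. In particular $\gamma\mapsto\gamma_\flat$ is $O(1)$-to-one. Also $|\gamma_\flat|\ll R^{m/D}$.
\item[(c)] $\nu(B(y,r))\ll R^{2\delta}r^{mn-\delta}$.
\item[(d)] If $y\in\supp\nu$, every $z\in\ZZ^D\setminus\{0\}$ is at distance $\gg|z|^{-n/m}$ from the plane $\omega^{-1}\binom yI\RR^n$. Indeed, the lattices $a_ru_{-y}\omega\ZZ^D=(a_rP^{-1}a_r^{-1})a_{rR}u_{-x}\ZZ^D$, $r\geq1$, stay in a fixed compact set.
\end{itemize}

From now on $\mu$ is this measure, $\delta$ is sufficiently small, and $N$ is large. We write $A\la B$ if $A\ll N^{C\delta}B$ with $C$ depending only on $m,n$. An error is \emph{negligible} if it is smaller than every power of $N$, and we omit such errors. Put $\Delta=N^\delta$.

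For $|\xi|\asymp N$ and $H\le N$ let $S(\xi,H)=(\xi^T\xi+H^2I)^{1/2}$. Fix a smooth $\Phi\geq0$ supported in the unit ball of $M$ and equal to $1$ near $0$. For a matrix $S$ of the form $S(\xi_0,H)$, define the local amplitude
\[
\Theta_S(x)=\frac{(\det S)^m}{\Delta^{mn}}\sup_\xi\Big|\int e(\langle\xi,x'\rangle)\,\Phi\big((x'-x)S/\Delta\big)\,d\mu(x')\Big|.
\]
The supremum is over all $\xi$ with $|S(\xi,H)\beta|\asymp|S\beta|$ for all $\beta\in\RR^n$, with fixed large constants. We call the integrand a \emph{packet at $x$}. Integration in $x$ and the ball condition on $\mu$ give, for every such $\xi$,
\begin{equation}\label{amp}
|\widehat\mu(\xi)|\ll\int\Theta_S(x)\,dx,\qquad\Theta_S\la1 .
\end{equation}

For the rest of this section assume \eqref{hyp}, and put
\begin{gather*}
T=N^{m/D},\qquad Q=N^k=T^n,\qquad X=T^{3/d},\\
H_0=N^{\alpha-\alpha^2/5},\qquad H_1=XH_0,\qquad H_2=X^4H_0 .
\end{gather*}
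The decay we aim for is $1/Q$. Since $X\le N^{\alpha^2/500}$, the three numbers $H_i$ lie in the range
\begin{equation}\label{range}
N^{\alpha-\alpha^2/5}\le H\le N^{\alpha-\alpha^2/10}.
\end{equation}
In this range $N/H\ge X^5T^2$ and $N/H\geq N^{1/10}$.

For a unit vector $b\in\RR^n$ let $\Pi_b$ be the projection onto $b^\perp$, let $\cU_b=\{z\in M:zb=0\}$, and let $\Theta_{b,H}=\Theta_S$ for $S=Nbb^T+H\Pi_b$. Call $x$ \emph{resonant} for $(b,H)$ if $\Theta_{b,H}(x)\ne0$ and there is a primitive $(p,q)\in\ZZ^D$ with
\begin{equation}\label{res}
\lambda:=|a_Nu_{-x}(p,q)|\la X,\qquad\dist(q,\RR b)\la XTH/N.
\end{equation}
The constants here are those produced at the end of Section \ref{s6}. For such $x$ we have $q\neq0$, and some $x_0\in\supp\mu$ has $|(x-x_0)S|\le\Delta$. Hence $|x_0q-p|\la XT^{-n/m}$, and $X$ may be replaced by $\lambda$ if $q\in\RR b$. As $x_0\in\Bad(m,n;c)$ and $|q|\le\lambda T$, we get
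\begin{equation}\label{qlarge}
|q|\ga T/X;\qquad\text{and if }q\in\RR b,\text{ then }\lambda\ga1\text{ and }|q|\ga T/\lambda .
\end{equation}

\begin{thm}\label{minor}
Let $H$ satisfy \eqref{range}, let $|\xi|\asymp N$, and let $S=S(\xi,H)$.
\begin{itemize}
\item[(i)] $\int\Theta_S\la T/Q$.
\item[(ii)] If the second singular value of $\xi$ is at least $XH$, then $\int\Theta_S\la1/Q$.
\item[(iii)] For every unit vector $b$, the integral of $\Theta_{b,H}$ over the non-resonant points is $\la1/Q$.
\end{itemize}
\end{thm}

Fix smooth even real functions $\kappa,\chi$ on $M$. We take $\kappa$ supported in $\{1/2\le|\xi|\le2\}$ with $\sum_{j\in\ZZ}\kappa(2^{j}\xi)=1$ for $\xi\ne0$, and $\chi$ compactly supported and equal to $1$ on $\{|\xi|\le2mn\}$. Define $\rho_{b,H}$ by
\[
\widehat{\rho_{b,H}}(\xi)=\widehat\mu(\xi)\,\kappa(\xi/N)\,\chi(\xi\Pi_b/H).
\]
Multiplying the convolution kernel by $\Phi(\,\cdot\,S/\Delta)$ changes it negligibly and makes it a superposition of packets. So $|\rho_{b,H}|\la\Theta_{b,H}$, with an error that is negligible both pointwise and in $L^1$.

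If $\RR b$ is a rational line, let $\hgt(b)$ be the length of its primitive vector, and put
\[
W_b(x)=\sum_{0\neq q\in\ZZ^n\cap\RR b}\ \sum_{p\in\ZZ^m}\big(1+|a_Nu_{-x}(p,q)|^2\big)^{-(m+2)/2}.
\]

\begin{thm}\label{major}
If $\hgt(b)\le X^2T$, then $\rho_{b,H_2}=\rho_b'+\rho_b''$, where $\rho_b'$ is real and supported in a fixed bounded set, $|\rho_b'|\la W_b$, and $\|\rho''_b\|_1\la1/Q$.
\end{thm}

\section{Badly approximable matrices}

We prove Theorem \ref{main} in three parts. The set $\Bad(m,n)$ is invariant under rational translations, so we work on the torus $M/\ZZ^{mn}$. Power decay passes between the torus and $M$ by periodisation and by multiplication with a smooth compactly supported function.

\begin{proof}[Proof of Theorem \ref{main}, Part 1: the upper bound]
We follow the counting idea of \cite{HY}, adding a step that removes the need for compact support. Let $\sigma$ be a probability measure with $|\widehat\sigma(\xi)|\ll|\xi|^{-s}$ for some $s>k$. We may assume $s<m$. For $\phi\in C_c^\infty(\RR^D)$ put $S_N\phi(x)=\sum_{z\in\ZZ^D\setminus0}\phi(a_Nu_{-x}z)$.

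Let $\psi$ be smooth, so that $\psi\sigma$ has the same decay as $\sigma$. Write $z=(p,q)$ and apply Poisson summation in $p$. The zero frequencies form a Riemann sum. The others are $aq^T$ with $a\in\ZZ^m\setminus0$, and they contribute to $\int S_N\phi\,\psi\,d\sigma$ at most a constant times
\[
N^{-k}\sum_{0<|q|\ll N^{m/D}}\ \sum_{a\ne0}(|a||q|)^{-s}(1+|a|N^{-n/D})^{-D}\ll N^{k-s}.
\]
Thus $\int S_N\phi\,\psi\,d\sigma\to\int\phi\int\psi\,d\sigma$.

Let $0<r<1$, and let $\phi_r$ be a smooth majorant of the indicator of $B(0,r)$ with integral $O(r^D)$. If $a_Nu_{-x}\ZZ^D$ has no non-zero vector in $B(0,r)$, then $S_N\phi(x)=O_r(1)$. Otherwise $|S_N\phi(x)|\ll r^{1-D}S_N\phi_r(x)$ by (F1), because the last minimum of a unimodular lattice is $\gg1$. So the points of the second kind contribute $O(r)$ to $\int|S_N\phi|\,d\sigma$ as $N\to\infty$.

We may therefore replace $\psi$ by the indicator of any Borel set, by approximation in $L^1(\sigma)$. But $S_N\phi$ vanishes on $\Bad(m,n;c)$ when $\phi$ is supported close enough to $0$. Hence $\sigma(\Bad(m,n))=0$.
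\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Part 2: adding mass]
Assume \eqref{hyp}. Fix $\epsilon>0$ and take $\delta$ small in terms of $\epsilon$. We find a lower semicontinuous integrable function $r\ge0$ such that $\mu+r\,dx$ has Fourier coefficients $O(|\xi|^{-k+2\epsilon})$.

Let $N$ be a large power of $2$. Below, $b$ runs over the rational directions, up to sign, with $\hgt(b)\le X^2T$, and $\xi$ is an integer matrix with $N/4\le|\xi|\le4N$. Fix orthonormal coordinates on $\cU_b$. Let $\mathcal T_b$ be the set of $\xi$ for which all coordinates of $\xi\Pi_b$ have modulus at most $H_b$. We choose $H_b\in[H_2,2H_2]$ at distance $\gg N^{-mn}$ from all the moduli that occur. A product of trapezoid functions then gives a real measure $\sigma_b$ on $\cU_b$, of total variation $O((\log N)^{mn})$, with $\widehat{\sigma_b}(\xi)=1_{\mathcal T_b}(\xi)$ for all our $\xi$. The sets $\mathcal T_b$ are disjoint, since distinct directions make an angle at least $(X^2T)^{-2}\ge XH_2/N$.

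Suppose first that $\xi$ lies in no $\mathcal T_b$. We claim that $|\widehat\mu(\xi)|\la1/Q$. If the second singular value of $\xi$ is at least $H_1$, this follows from \eqref{amp} and Theorem \ref{minor}(ii) with $H=H_0$. Otherwise let $b_1$ be the top right singular vector of $\xi$. A resonant point for $(b_1,H_1)$ would give, by \eqref{res} and \eqref{qlarge}, a direction $b$ of height $\la XT$ at an angle $\la X^2H_1/N$ from $\pm b_1$. Then $|\xi\Pi_b|\la X^2H_1=H_2/X$, so that $\xi\in\mathcal T_b$. Hence there are no resonant points, and Theorem \ref{minor}(iii) gives the claim.

For $\xi\in\mathcal T_b$, Theorem \ref{major} gives
\begin{equation}\label{intube}
|\kappa(\xi/N)\widehat\mu(\xi)-\widehat{\rho_b'}(\xi)|\la1/Q .
\end{equation}
Put $\lambda_q=(1+|q|^2/T^2)^{1/2}$ and $\phi(w)=(1+|w|^2)^{-(m+2)/2}$ for $w\in\RR^m$. The function $\widehat\phi$ decays rapidly, and Poisson summation gives
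\begin{equation}\label{poisson}
W_b(x)=\frac1Q\sum_{0\ne q\in\ZZ^n\cap\RR b}\lambda_q^{-2}\sum_{a\in\ZZ^m}\widehat\phi(\lambda_qN^{-n/D}a)\,e(\langle aq^T,x\rangle).
\end{equation}
In particular $\int W_b\ll T/(Q\hgt(b))$. So if $\hgt(b)\ge TN^{-\epsilon}$, then $|\widehat{\rho_b'}|\la N^\epsilon/Q$.

Call the other directions \emph{low}. For each low $b$ let $f_b$ be the periodisation of $K_N*\sigma_b*\rho_b'$. Here $\widehat{K_N}(\xi)=\tilde\kappa(\xi/N)$, where $\tilde\kappa$ is smooth, even and real, is supported in $\{1/4\le|\xi|\le4\}$, and equals $1$ on $\supp\kappa$. By the claim and \eqref{intube}, the expression
\begin{equation}\label{rest}
\kappa(\xi/N)\widehat\mu(\xi)-\sum_{b\text{ low}}\widehat{f_b}(\xi)
\end{equation}
is $\la N^\epsilon/Q$ in modulus for all integer $\xi$, and it vanishes unless $|\xi|\asymp N$.

The continuous function $W_b$ is invariant under translation by $\cU_b$, and $W_b(x+z)\ll(1+N|z|)^{m+2}W_b(x)$. Therefore $|f_b|\la W_b$. For a suitable $C$, the function
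\[
r_N=\sum_{b\text{ low}}(N^{C\delta}W_b-f_b)
\]
is thus continuous and non-negative, and
\[
\int r_N\la\sum_{b\text{ low}}\frac{T}{Q\hgt(b)}\ll N^{-\epsilon(n-1)}.
\]
So $r=\sum_Nr_N$ is integrable and lower semicontinuous.

An integer matrix $\xi\neq0$ has $O(|\xi|^\epsilon)$ factorisations $aq^T$, by the divisor bound, and each satisfies $\lambda_qN^{-n/D}|a|\ge|\xi|/N$. By \eqref{poisson},
\[
\sum_b|\widehat{W_b}(\xi)|\ll|\xi|^\epsilon N^{-k}(1+|\xi|/N)^{-k-1}.
\]
Summing this bound and \eqref{rest} over $N$ gives $|\widehat\mu(\xi)+\widehat r(\xi)|\ll|\xi|^{-k+2\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Part 3: moving the added mass]
Rescale $\mu$ and $r$ so that $\mu+r\,dx$ has mass $1$, and let $c>0$ be the mass of $\mu$. Fix $0<s<k-2\epsilon$ and put $\|\sigma\|_s=\sup_\xi(1+|\xi|)^s|\widehat\sigma(\xi)|$. Let $\mu^{(l)}$ and $r^{(l)}$ be the averages of $\mu$ and $r$ over the translations in $l^{-1}\ZZ^{mn}/\ZZ^{mn}$. Then $\mu^{(l)}$ is carried by $\Bad(m,n)$. The averaging removes all frequencies outside $l\ZZ^{mn}$. Hence, for every smooth $f$, as $l\to\infty$,
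\[
\|f\mu^{(l)}+fr^{(l)}-f\|_s\to0,\qquad\int fr^{(l)}\to(1-c)\int f .
\]

We define measures $\sigma_j$ carried by $\Bad(m,n)$ and lower semicontinuous integrable functions $F_j\ge0$, starting from $\sigma_0=0$ and $F_0=1$. Given $F_j$, choose a smooth $f$ with $0\le f\le F_j$ and $\int f\ge\frac12\int F_j$, and put
\[
\sigma_{j+1}=\sigma_j+f\mu^{(l)},\qquad F_{j+1}=F_j-f+fr^{(l)} .
\]
If $l$ is large, then $\int F_{j+1}\le(1-c/3)\int F_j$, and $\sigma_j+F_j\,dx$ changes by at most $2^{-j-2}$ in the norm $\|\cdot\|_s$. The increasing limit $\sigma$ of the $\sigma_j$ is carried by $\Bad(m,n)$ and satisfies $\|\sigma-dx\|_s\le1/2$. So $\sigma\ne0$ and $\dim_F\Bad(m,n)\ge2s$. Finally, $s$ can be taken arbitrarily close to $k$.
\end{proof}

\section{Nearly square matrices}

\begin{proof}[Proof of Theorem \ref{compact}]
The upper bound is in Theorem \ref{main}. Under \eqref{hyp}, Theorem \ref{minor}(i) and \eqref{amp} give $\dim_{FC}\Bad(m,n)\ge2k-2m/D=2k(1-1/n)$. So suppose that \eqref{hyp} fails. We may take $D$ large, and then $2k=m+O(m^{2/3})$. It suffices to prove that $|\widehat\mu(\xi)|^2\la N^{-m+O(m^{2/3})}$ for $|\xi|=N$.

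Use Theorem \ref{measure} with $R=N^{m^{-1/3}+o(1)}$. Put $L=N/R$, $j=\lceil m^{2/3}\rceil$, $r=m-j+1$ and $\phi_\gamma(y)=\langle\xi,g_\gamma y\rangle$. Let $\chi_0$ be a smooth cutoff equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|<2\}$. The function $f=\chi_0\sum p_\gamma e(-\phi_\gamma)$ has negligible Fourier transform outside a ball of radius $O(L)$. By (c), smoothing $\nu$ at scale $1/L$ gives a function of $L^2$ norm $\la1$. Therefore
\[
|\widehat\mu(\xi)|^2\la\|f\|_2^2\le\sum_{\gamma,\gamma'}p_\gamma p_{\gamma'}\Big|\int\chi_0^2\,e(\phi_\gamma-\phi_{\gamma'})\,dy\Big| .
\]
The matrices of rank less than $r$ have codimension at least $j^2$. By (b), the pairs for which the $r$-th singular value of $c_\gamma(0)-c_{\gamma'}(0)$ is below $1/R$ have total weight $\la R^{-j^2}$.

Take any other pair, and put $\psi=\phi_\gamma-\phi_{\gamma'}$. Integration by parts on cubes of side $L^{-1/2}$ bounds the integral by a constant times the measure of $\Sigma=\{|y|\le2:|\nabla\psi(y)|\le\Delta\sqrt L\}$. By \eqref{local}, the Hessian of $\psi$ at $y\in\Sigma$ is, up to $O(\Delta\sqrt L)$, the form $-2\langle\eta,zcz\rangle$. Here $\eta=\nabla\phi_\gamma(y)$ has norm $\asymp L$, and
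\[
c=c_\gamma(y)-c_{\gamma'}(y)=(I+c_\gamma(0)y)^{-1}\big(c_\gamma(0)-c_{\gamma'}(0)\big)(I+yc_{\gamma'}(0))^{-1}
\]
has $r$ singular values $\gg1/R$.

We claim that this form has $2r-2$ singular values $\gg L/R^4$. Perturb the top $r$ singular vectors of $c$ by small multiples of $1/R$. This gives bounded matrices $V_1,V_2$ of sizes $m\times r$ and $n\times r$ such that $c'=V_2^TcV_1$ has $|c'^{-1}|\ll R$ and $|V_1^T\eta V_2|\gg L/R^2$. The substitution $z=V_1Zc'^{-1}V_2^T$ has norm $O(R)$ and turns the form into $\tr(\eta'Z^2)$ with $|\eta'|\gg L/R^2$. By compactness it remains to see that $Z\mapsto\eta'Z+Z\eta'$ has rank at least $2r-2$ whenever $\eta'\ne0$. This is clear for scalar $\eta'$. Otherwise the elementary matrix $E_{21}$ is a limit of multiples of conjugates of $\eta'$, and for $E_{21}$ the rank is $2r-2$. This proves the claim.

So at each point of $\Sigma$ some minor of order $2r-2$ of the Hessian is $\gg(L/R^4)^{2r-2}$ in modulus. Fix the variables outside this minor. The corresponding components of $\nabla\psi$ are rational functions of bounded degree, so B\'ezout's theorem and a change of variables give $\vol\Sigma\la(R^4/\sqrt L)^{2r-2}$. Altogether
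\[
|\widehat\mu(\xi)|^2\la R^{-j^2}+(R^9/N)^{m-j}\la N^{-m+O(m^{2/3})}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{measure}}\label{s5}

We cut bounded orbits into pieces whose endpoints agree up to summable errors, so that the pieces can be joined freely.

Let $R_j=4^{j^2}$, $r_j=R_j/R_{j-1}$ and $\epsilon_j=\epsilon_0/(j+1)^2$, with $\epsilon_0$ small in terms of $D$. The set $\Bad(m,n)$ has full dimension in every ball \cite{S69}. So Frostman's lemma gives a probability measure $\sigma$ on a compact set $K\subset\Bad(m,n;c_0)\cap B(0,\epsilon_0)$, for some $c_0$, with $\sigma(B(x,r))\ll r^{mn-\delta/2}$. For $x\in K$ choose measurably $\gamma_j(x)\in\Gamma$ with
\[
a_{R_j}u_{-x}\gamma_j(x)=e_j(x)\omega_j(x),\qquad|e_j(x)-I|\le\epsilon_j .
\]
Here $\omega_j(x)$ takes $O(j^{2D^2})$ values, all in one compact subset of $G$, and $\gamma_0=\omega_0=I$.

There are $R_j^{o(1)}$ possible strings $(\omega_1(x),\dots,\omega_j(x))$. By the Borel--Cantelli lemma, the sequence $(\omega_j)$ of a $\sigma$-typical point therefore satisfies
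\[
\sigma(K_j)\ge R_j^{-o(1)},\qquad\text{where }K_j=\{x\in K:\omega_i(x)=\omega_i\text{ for all }i\le j\}.
\]
Fix such a sequence. The digits of level $j$ form the finite set $\mathcal A_j=\{\gamma_{j-1}(x)^{-1}\gamma_j(x):x\in K_j\}$. For a digit $\beta\in\mathcal A_j$ arising from $x$, put
\[
h_\beta=\omega_{j-1}\beta\omega_j^{-1}=e_{j-1}(x)^{-1}a_{r_j}^{-1}e_j(x).
\]
It contracts $\{|y|\le2\}$ into $\{|y|\le1\}$. Choose $\beta_j\in\mathcal A_j$ uniformly and independently, and put $y_j=\lim_lh_{\beta_{j+1}}\cdots h_{\beta_l}0$. Let $\mu$ be the law of $y_0$. For $R=R_j$, let $\nu$ be the law of $y_j$, let $\omega=\omega_j$, and let $(p_\gamma)$ be the law of $\beta_1\cdots\beta_j$. This gives the decomposition of $\mu$.

If $e$ is near $I$ and $|y|\le3$, then $eu_y=u_{ey}P$ with $P$ block lower triangular and $|P-I|\ll|e-I|$. Also $|a_rPa_r^{-1}-I|\le|P-I|$ for $r\ge1$. In the product $h_{\beta_1}\cdots h_{\beta_j}u_y$, move the factor $u$ and then the diagonal factors to the left. Since $\sum\epsilon_j$ is small, we obtain \eqref{cocycle}. The same formula holds for a single $h_{\beta_j}$, with $r_j$ in place of $R$.

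Next we show that the orbit of $x=y_0$ is uniformly bounded. Let $x'\in K_j$ give rise to $\beta_j$, and put $g=u_{-y_{j-1}}e_{j-1}(x')^{-1}$. The two formulas just proved give
\[
a_{R_{j-1}}u_{-x}\ZZ^D=Pg\,a_{R_{j-1}}u_{-x'}\ZZ^D,\qquad a_{r_j}ga_{r_j}^{-1}=P'u_{-y_j}e_j(x')^{-1},
\]
with $P,P'$ bounded and block lower triangular. Thus $a_rPga_r^{-1}$ is bounded at $r=1$ and at $r=r_j$, and hence in between. So for $R_{j-1}\le R\le R_j$ the orbit of $x$ stays within bounded distance of the orbit of $x'\in K$. It follows that $\supp\mu\subset\Bad(m,n;c)$ for some $c$.

Finally let $n_j=\prod_{i\le j}\#\mathcal A_i$. Each $x\in K_j$ is within $O(1/R_j)$ of $\gamma_j(x)\omega_j^{-1}0$, so $n_j\ge R_j^{mn-\delta/2-o(1)}$. Conversely, suppose $h_{\beta_1}\cdots h_{\beta_j}0$ is within $O(1/R_j)$ of a given $x$. Then $a_{R_i}u_{-x}\beta_1\cdots\beta_i$ is bounded for each $i\le j$, which leaves $O(1)^j=R_j^{o(1)}$ words. Hence $n_j\le R_j^{mn+o(1)}$, and both $p_\gamma$ and $\mu(B(x,1/R_j))$ are at most $R_j^{o(1)}/n_j$. Since $p_\gamma\geq1/n_j$ and $R_{j+1}=R_j^{1+o(1)}$, the remaining assertions follow. \qed

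\section{Proof of Theorem \ref{minor}}\label{s6}

Let $R$ be the largest number $4^{j^2}$ not exceeding $H/\Delta^2$, so that $H\la R$. Put $L=N/H$ and $U=H^{m/D}$. Write $S=HO\tau O^T$, with $O$ orthogonal and $\tau$ diagonal with entries
\[
L\asymp\tau_1\ge\dots\ge\tau_m\ge\tau_{m+1}=\dots=\tau_n=1 .
\]

\subsection*{Orthogonality}
For $\gamma\in\Gamma_R$ and $|y|\le2$ define the box
\[
B(\gamma,y)=y+\{z:|zE_\gamma(y)^{-1}S|\le\Delta R\}.
\]
All boxes have comparable volume. Call two boxes \emph{close} if each lies in an $N^{O(\delta)}$-fold dilate of the other. Take a maximal family $\mathfrak B$ of boxes in which no two lie in each other's doubles. Every box is close to at least one and to $\la1$ members of $\mathfrak B$. Assign each pair $(\gamma,y)$ to one such member. Call the pair \emph{active} if the set $\{x':|(x'-g_\gamma y)S|\le\Delta\}$ meets $g_\gamma(\supp\nu)$.

For $B\in\mathfrak B$ let $c(B)$ be the supremum of $|\int\phi\circ g_\gamma\,d\nu|/\vol B$, over the pairs $(\gamma,y)$ assigned to $B$ and the packets $\phi$ at $g_\gamma y$. By Theorem \ref{measure} and (c),
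\begin{equation}\label{thetac}
\Theta_S(x)\la\sum_{\substack{(\gamma,y)\text{ active}\\g_\gamma y=x}}c(B_{\gamma,y}),\qquad c(B)\la1,
\end{equation}
where $B_{\gamma,y}$ is the assigned box. This and the next lemma hold whenever $H$ and $L$ are at least fixed positive powers of $N$; they do not need \eqref{range}.

\begin{lma}\label{bessel}
We have $\sum_{B\in\mathfrak B}c(B)^2\vol B\la1$.
\end{lma}

\begin{proof}
Let $\phi$ be a packet at $x=g_\gamma y$ with frequency $\xi$. Substitute $z=\Delta R\,ZS^{-1}E$ in \eqref{local}. For bounded $Z$,
\[
(g_\gamma(y+z)-x)S/\Delta=A(I+\Delta R\,ZS^{-1}C)^{-1}Z=AZ+O(1/\Delta),
\]
with the same bound on all derivatives of the error. Since $\xi S^{-1}$ is bounded, $\phi\circ g_\gamma$ equals $e(\Delta\langle\zeta_0,Z\rangle)$ times a uniformly smooth bump function of $Z$, where $\zeta_0=A^T\xi S^{-1}$. Its Fourier transform is therefore negligible except at the frequencies $\eta=R^{-1}\zeta SE^{-T}$ with $|\zeta-\zeta_0|\le\Delta^{-1/2}$. These satisfy $|\eta|\la L$ and
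\[
R|\eta\beta|+H|\beta|\asymp|SE^{-T}\beta|\qquad(\beta\in\RR^n).
\]
So any such $\eta$ determines the shape of $B(\gamma,y)$ up to constants. Two of the functions $\phi\circ g_\gamma$ thus have negligible inner product unless their boxes are close. In pairing them with $\nu$ we may smooth $\nu$ at a scale $\ga1/L$, which by (c) gives a function of $L^2$ norm $\la1$. The lemma follows from Bessel's inequality for almost orthogonal families.
\end{proof}

For a Borel set $\cE\subset M$ put
\begin{gather*}
\mathfrak m(B)=R^{-mn}\sum_\gamma\vol\{y:(\gamma,y)\text{ is active},\ g_\gamma y\in\cE,\ B_{\gamma,y}=B\},\\
\mathcal I(\cE)=\sum_{B\in\mathfrak B}\mathfrak m(B)^2/\vol B .
\end{gather*}
By \eqref{thetac}, Lemma \ref{bessel} and Cauchy--Schwarz, $\int_\cE\Theta_S\la\sum c(B)\mathfrak m(B)\la\mathcal I(\cE)^{1/2}$. So Theorem \ref{minor} follows from the next lemma, whose proof occupies the rest of this section.

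\begin{lma}\label{collision}
We have $\mathcal I(M)\la T^2/Q^2$. If $\tau_2\geq X$, then $\mathcal I(M)\la Q^{-2}$. If $S=Nbb^T+H\Pi_b$ and $\cE$ is the set of non-resonant points, then $\mathcal I(\cE)\la Q^{-2}$.
\end{lma}

\subsection*{Reduction to a lattice point count}
Suppose that $B(\gamma,y)$ and $B(\gamma',y')$ are close. Then $y'$ lies in a dilate of $B(\gamma,y)$, and the second formula in \eqref{local} allows us to replace $y'$ by $y$ in comparing the shapes. We get
\begin{equation}\label{col}
|\tau^{-1}O^TE_{\gamma'}(y)E_\gamma(y)^{-1}O\tau|\la1 .
\end{equation}
If $(\gamma,y)$ is active, then
\begin{equation}\label{act}
|(y-y_0)E_\gamma(y)^{-1}O\tau|\la1\quad\text{for some }y_0\in\supp\nu .
\end{equation}
Hence $\mathcal I(\cE)\la R^{-2mn}\sum_{\gamma,\gamma'}\vol\{y:g_\gamma y\in\cE,\text{ and \eqref{col}, \eqref{act} hold}\}$.

Both conditions stay true if $\tau$ is replaced by $\tau^\theta$ with $0\le\theta\le1$. If $\det\tau>H^m$ we make this replacement so that $\det\tau=H^m$, and call this the \emph{truncated case}. In all cases put
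\[
V=H^{-m}\det\tau\le1,\qquad\mathfrak v=\prod_{i>j}\tau_i/\tau_j .
\]

Let $Y$ range over the $n\times n$ matrices with $|Y_{ij}|\le\frac1{2n}\min(1,\tau_i/\tau_j)$, a set of measure $\asymp\mathfrak v$. Consider the $D\times n$ matrices
\[
v=\omega^{-1}\binom yIE_\gamma(y)^{-1}O(I+Y).
\]
Their singular values are $\asymp1$, and $(y,Y)\mapsto v$ is injective with Jacobian $\asymp1$. Let $\mathcal F$ be the set of all $v$ that arise from pairs satisfying \eqref{act} and $g_\gamma y\in\cE$. By \eqref{local}, if \eqref{col} holds then both $\gamma$ and $\gamma'$ are counted by
\[
\pi(v)=R^{-mn}\#\{\gamma\in\Gamma_R:|\tau^{-1}O^T\gamma_\flat v\tau|\la U\}.
\]
Therefore $\mathcal I(\cE)\la\mathfrak v^{-1}\int_{\mathcal F}\pi(v)^2\,dv$.

Let $v_1,\dots,v_n$ be the columns of $v$, and let $\cN(v)$ be the number of integer points in
\[
\mathcal K(v)=\Big\{\sum_j\theta_jv_j+w:\ |\theta_j|\le\tau_j/U,\ |w|\le1/U\Big\}\subset\RR^D,
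\]
a body of volume $\asymp V$. We claim that $\pi(v)\la\mathfrak v\,\cN(v)^{n-1}$.

By (b) it is enough to count all integer matrices $\gamma_\flat$ of norm $O(U)$ that satisfy the condition. By Laplace expansion we can order the rows so that all leading minors of $O$ are $\gg1$ in modulus. For $j<i$, the vector $\gamma_\flat v_j$ lies within $\la U\tau_i/\tau_j$ of the span of the first $i-1$ columns of $O$. So its first $i-1$ coordinates determine its $i$-th coordinate to that accuracy. Given the first $i-1$ rows of $\gamma_\flat$, any two choices for row $i$ thus differ by an integer vector $z$ with
\[
|z|\ll U,\qquad|z\cdot v_j|\la U\tau_i/\tau_j\quad(j<i).
\]
The polar of this body lies in a bounded dilate of $\mathcal K(v)$. By (F1) there are $\la U^D\cN(v)\prod_{j<i}\tau_i/\tau_j$ choices for row $i\geq2$. There are $O(U^D)$ choices for the first row, and $U^{Dn}=H^{mn}$. This proves the claim, and so
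\begin{equation}\label{moment}
\mathcal I(\cE)\la\mathfrak v\int_{\mathcal F}\cN(v)^{2n-2}\,dv .
\end{equation}

\subsection*{The distribution of $\cN$}
Suppose that exactly $j$ successive minima of $\mathcal K(v)$ are at most $1$. If $j=0$ or $j=D$, then $\cN(v)\ll1$, because $V\le1$. For $1\le j<D$ we claim that the set of such $v$ with $\cN(v)\ge t$ has measure $O(V^jt^{-D})$.

By Gram--Schmidt, $\mathcal K(v)$ is comparable to a rotation of a fixed ellipsoid $g^{-1}B(0,1)$ with $\det g\asymp1/V$, and the rotation has bounded density with respect to Haar measure. By (F1), some primitive sublattice of rank $j$ has covolume $O(1/t)$ in the norm of the rotated ellipsoid. By (F2), the mean number of such sublattices is
\[
\ll t^{-D}\int|gw|^{-D}\,dw=t^{-D}|\det g|^{-j}.
\]
Here $w$ runs over the Grassmannian of $j$-planes, represented by unit $j$-vectors. The equality holds because $|\det g|^j|gw|^{-D}$ is the Jacobian of the action of $g$ on the Grassmannian. This proves the claim.

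Next, \eqref{act} shows that for $v\in\mathcal F$ each $v_i$ is within $\la1/\tau_i$ of the plane $\omega^{-1}\binom{y_0}I\RR^n$. So all of $\mathcal K(v)$ is within $\la1/U$ of that plane. By (d), its integer points are $\ga U^{m/n}$ apart, whence
\[
\cN(v)\la\cN_*:=\prod_i\max(1,\tau_iH^{-m/n}).
\]
If $j=1$, then $\cN=\cN(v)$ is comparable to the reciprocal of the first minimum. So there is a non-zero integer vector of length $O(\tau_1/(U\cN))$ within $\la1/(U\cN)$ of the plane, and (d) gives
\[
\cN(v)\la\cN_1:=\tau_1^{n/D}/U .
\]
Since $2n-2-D=d-2$, summing over dyadic $t$ in \eqref{moment} yields
\begin{equation}\label{three}
\mathcal I(\cE)\la\mathfrak v+\mathfrak vV\min(\cN_1,\cN_*)^{d-2}+\mathfrak vV^2\cN_*^{d-2}.
\end{equation}

\subsection*{The exponents}
Write $H=N^h$, $\ell=1-h$, $s_0=hm/n$ and $r(s)=\#\{i:\tau_i>N^s\}$ for $s>0$. The function $r$ is non-increasing, at most $m$, and supported in $[0,1]$. Also $s_0\le1-\alpha\le\ell$, and
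\[
\log_N\mathfrak v=-\int_0^1r(n-r),\qquad\log_NV=\int_0^1r-mh,\qquad\log_N\cN_*=\int_{s_0}^1r .
\]
We first note that
\begin{equation}\label{num}
mh\big(2+(d-2)s_0\big)\ge2k .
\end{equation}
As $h\ge0.8\alpha$, it suffices that $(d-2)s_0\ge1.25/\alpha-0.75$. If $\alpha\ge0.9$, then $(d-2)s_0\geq0.72(d-2)/(d+1)>0.7$, which is enough. If $\alpha<0.9$, then $m/n>1/20$, so $(d-2)s_0\geq d\alpha/50\ge20/\alpha$.

In the truncated case $\int r=mh$. Using $n-r\ge d$ we find
\[
-\log_N(\mathfrak v\,\cN_*^{d-2})\ge2\int_0^1r+(d-2)\int_0^{s_0}r\ge mh\big(2+(d-2)s_0\big)\ge2k .
\]
So $\mathcal I(M)\la Q^{-2}$, and the lemma holds in this case.

Now suppose that there was no truncation. Up to constant factors $\tau_1=L$, so that $r\ge1$ on $(0,\ell)$. We treat the three terms of \eqref{three} in turn.

The first term is $\ll Q^{-2}$, since $(n-1)\ell\ge(n-1)(1-\alpha+\alpha^2/10)\ge n(1-\alpha)=2k$.

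For the third term,
\[
-\log_N(\mathfrak vV^2\cN_*^{d-2})=2mh+\int_0^{s_0}r(n-r-2)+\int_{s_0}^\ell r(m-r).
\]
If $r(s_0)=m$, this is at least $2mh+m(d-2)s_0\ge2k$, by \eqref{num}. Otherwise it is at least
\begin{align*}
2mh+(n-3)s_0+(m-1)(\ell-s_0)&=m+mh(1+d/n)-\ell-2s_0\\
&\ge2k+\tfrac35m\alpha^2-3(1-\alpha)-\tfrac15\alpha^2\ \ge\ 2k .
\end{align*}
Here we used $h(1+\alpha)\ge\alpha+\frac35\alpha^2$, $1-\alpha=2m/D$ and $D\alpha^2\geq1000$. So the third term is also $\ll Q^{-2}$.

For the second term, note that $r(n-1-r)\ge(n-2)+(n-4)$ when $2\le r\le m$. Hence
\[
\mathfrak vV\cN_1^{d-2}\ll L^{2-n}\tau_2^{4-n}H^{-m}\big(L^{n/D}H^{-m/D}\big)^{d-2}=\frac{T^2}{Q^2}\,\tau_2^{4-n}.
\]
Since $X^{n-4}\ge T^2$, the first two assertions of Lemma \ref{collision} follow.

For the last assertion we have $\tau=\mathrm{diag}(L,1,\dots,1)$, and $b$ is the first column of $O$. As $X^{d-2}\ge T^2$, it suffices to show that if $j=1$ and $\cN(v)\ge\cN_1/X$, then $x=g_\gamma y$ satisfies \eqref{res}. (Points with $\Theta_{b,H}(x)=0$ do not contribute to the integral in Theorem \ref{minor}(iii), and we omit them from $\cE$.) In this situation there is a primitive integer vector
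\[
z=\theta v_1+O(XL^{-n/D}),\qquad|\theta|\ll XL^{m/D}.
\]
The bounded matrix $a_Ru_{-x}\gamma=Pu_{-y}\omega$ maps $v_1$ to within $O(1/L)$ of the line $\RR(0,b)$. So for $(p,q)=\gamma z$ we have
\[
a_Ru_{-x}(p,q)=\theta'(0,b)+O(XL^{-n/D}),\qquad|\theta'|\ll XL^{m/D}.
\]
Since $R\le H\la R$ and $HL=N$, this gives \eqref{res}. \qed

\section{Proof of Theorem \ref{major}}\label{s7}

The function $\rho_{b,H_2}$ is a long average of a more local function. At a resonant point, this average runs along a unipotent orbit that fixes a lattice vector. We show that such averages are very rarely much larger than their mean.

Put $H=H_2$, $L=N/H$, $L'=X^{5/\alpha}$, $H'=N/L'$ and $J=L/L'$. By \eqref{hyp},
\[
L\geq N^{0.1},\qquad L'=N^{15m/d^2}\le N^{0.0075},\qquad X^{2D}\le N^{0.006m},\qquad T^2\le N^{0.002m}.
\]
Therefore
\begin{equation}\label{room}
X^{2D}J^{-m/2}L'^{\,2m}\le T^{-2}.
\end{equation}

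Write $\bb=(0,b)\in\RR^D$. We use the boxes of Section \ref{s6} for both $\Theta_{b,H}$ and $\Theta_{b,H'}$. To a pair $(\gamma,y)$ with $x=g_\gamma y$ attach the projective point
\[
[\gamma^{-1}u_x\bb]=[\omega^{-1}(y\beta,\beta)],\qquad\beta=E_\gamma(y)^{-1}b .
\]
At scale $H$, the box $B(\gamma,y)$ is close to $\{y':|(y'-y)\beta|\le1/L,\ |y'-y|\le1\}$. So it has volume $L^{-m}N^{O(\delta)}$, and two boxes are close exactly when their points are within $\la1/L$. The same holds at scale $H'$ with $L'$.

Let $x$ be resonant for $(b,H)$, with vector $(p,q)$. An integer vector off the line $\RR b$ is at distance at least $1/\hgt(b)$ from it. Since $L\ge X^5T^2$, condition \eqref{res} forces $q\in\RR b$. Call $x$ \emph{exceptional} if
\[
|\rho_{b,H}(x)|>N^{C_2\delta}\lambda^{-m-2},
\]
where $C_2$ is a large constant. Let $\rho_b'$ be the restriction of $\rho_{b,H}$ to the resonant points that are not exceptional. Then $|\rho'_b|\la W_b$, because $\lambda\ga1$. By Theorem \ref{minor}(iii) and \eqref{amp}, it remains to show that the exceptional points have measure $\la1/Q$.

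At the cost of logarithms we fix the dyadic sizes of $\lambda$ and of $|q|/T$, and denote them by $\lambda\geq\lambda_0$. By \eqref{qlarge}, $1\la\lambda\la X$ and $\lambda_0\ga1/\lambda$. Let $e_1$ be the first coordinate vector, and put
\[
s=\lambda/\lambda_0,\qquad w=a_L^{-1}(\lambda e_1,\lambda_0b),\qquad w'=a_Jw .
\]
Then $1\le s\la X^2$. The vector $w$ is parallel to $\bb+(s/L)e_1$ and has length $\asymp\lambda_0L^{m/D}$. The same holds for $w'$ with $L'$.

Let $G_w\cong\SL_{D-1}(\RR)\ltimes\RR^{D-1}$ be the stabiliser of $w$, with Haar measure normalised to give a fixed small ball mass $\asymp1$. Let $\Omega_w$ be the set of unimodular lattices that contain $w$ as a primitive vector. It is a single $G_w$-orbit and carries an invariant probability measure. Rescaling $w$ to unit length by a diagonal element shows that its Haar volume is $\asymp|w|^D$. Consequently, if $\Lambda\in\Omega_w$ has a basis of norm $\la1$, and $\mathcal V\subset G_w$ consists of elements of norm $\la1$, then
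\begin{equation}\label{haar}
\operatorname{Prob}(\mathcal V\Lambda)=N^{O(\delta)}|w|^{-D}\operatorname{Haar}(\mathcal V).
\end{equation}
The map $a_J:\Omega_w\to\Omega_{w'}$ preserves probability.

\subsection*{A majorant on the space of lattices}
For a projective point $v$, let $c^*(v)$ be the largest $c(B)$ among the boxes at scale $H'$ whose point is within $N^{C_1\delta}/L'$ of $v$. Define
\[
\Psi(\Lambda)=\sup\{c^*([g^{-1}\bb]):g\in G,\ g\ZZ^D=\Lambda,\ |g|\le N^{C_1\delta}\},
\]
where empty suprema are $0$. Then $\Psi\la1$. Suppose that $h\in G$ has norm $\la1$ and moves the line $\RR\bb$ through an angle $\la1/L'$. Taking $g=ha_{H'}u_{-x}\gamma$ and using \eqref{thetac} and (a), we get
\begin{equation}\label{maj}
|\rho_{b,H'}(x)|\la\Psi(ha_{H'}u_{-x}\ZZ^D)\qquad(x\in M).
\end{equation}
We choose $C_1$ large enough for the elements $h$ used below, whose bounds do not depend on $C_1$. The constant $C_2$ is chosen afterwards.

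We estimate the mean of $\Psi$ on $\Omega_{w'}$. Fix a projective ball of radius $1/L'$. Consider the lattices $g\ZZ^D\in\Omega_{w'}$ with $|g|\la1$ and $[g^{-1}\bb]$ in this ball. The primitive vector $g^{-1}w'$ has length $\la|w'|$, and its direction is known to within $\la s/L'$. Since
\[
|w'|^2s/L'\asymp\lambda_0\lambda L'^{\,-\alpha}\la X^{-3},
\]
this vector is determined up to sign. So $g=hg_0$, with at most two choices of $g_0$ and with $h\in G_{w'}$ of norm $\la1$. The condition on $[g^{-1}\bb]$ determines $h^{-1}e_1$ modulo $\RR w'$ to within $\la1/s+s/L'\ll1/s$. By \eqref{haar}, these lattices have probability $\la|w'|^{-D}s^{1-D}$.

By Lemma \ref{bessel}, the sum of $\sup(c^*)^2$ over a boundedly overlapping cover by such balls is $\la L'^{\,m}$. Thus $\int\Psi^2\la\lambda_0^{-D}s^{1-D}\la\lambda^{2-D}$. As $D-2\geq2m+4$, we conclude that
\begin{equation}\label{mean}
\overline\Psi:=\int_{\Omega_{w'}}\Psi\la\lambda^{-m-2}.
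\end{equation}

\subsection*{The spectral gap}
Let $z_0=(s/L')e_1b^T$. The group $G_{w'}$ contains $u_{z_0}\SL(\RR^m\oplus b^\perp)u_{-z_0}$, which in turn contains every $u_z$ with $z\in\cU_b$. This copy of $\SL_{D-1}(\RR)$ acts ergodically on $\Omega_{w'}$, because $\SL_{D-1}(\ZZ)$ acts ergodically on the $(D-1)$-torus. So (F3) applies to the functions of mean zero. As in \cite{Oh}, we apply it to several commuting copies of $\SL_2(\RR)$ at once.

Take an orthonormal basis $b_1,\dots,b_{n-1}$ of $b^\perp$. For $i\le m$, the plane spanned by $e_i$ and $b_i$ gives a copy of $\SL_2(\RR)$ containing the elements $u_{te_ib_i^T}$. These $m$ copies commute. Let $\widetilde\Psi$ be the average of $\Psi$ over their torus $\SO(2)^m$ against a smooth probability density of width $1/L'$. For $\Lambda\in\Omega_w$ let $f(\Lambda)$ be the mean of $\widetilde\Psi(u_{Jz}a_J\Lambda)$, where $z$ runs over the cube in $\cU_b$ of side $\Delta^2$ centred at $0$ with axes $e_ib_l^T$.

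Split $\widetilde\Psi-\overline\Psi$ into eigenfunctions of $\SO(2)^m$. Their $L^2$ norms have sum $\la L'^{\,m}$, as one sees by differentiating at most once in each angle. By (F3), the average along $e_ib_i^T$ multiplies the norm of an eigenfunction of the $i$-th circle by $O(J^{-1/4})$. It commutes with the other circles, so the $m$ gains multiply. The averages along the remaining axes are contractions. Hence $\|f-\overline\Psi\|_2\la J^{-m/4}L'^{\,m}$, and
\begin{equation}\label{cheb}
\operatorname{Prob}\big(f\ge\overline\Psi+\lambda^{-m-2}\big)\la\lambda^{2m+4}J^{-m/2}L'^{\,2m}.
\end{equation}

\subsection*{Counting the exceptional boxes}
Let $x$ be exceptional, with the dyadic sizes fixed above, and put $\Lambda_x=a_Hu_{-x}\ZZ^D$. There is $l\in G$ with $l\,a_Hu_{-x}(p,q)=w$, of the form $l=l_0u_{z_1}$. Here $|z_1|\ll1/L$, and $l_0$ is bounded and block diagonal and preserves $\RR b$ and $b^\perp$. Indeed, $z_1$ can be chosen to give the first component of $u_{Lz_1}a_Nu_{-x}(p,q)$ length $\asymp\lambda$, and $l_0$ then adjusts both components. Put
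\[
\mathcal V=\{h\in G_w:|h-I|\le\Delta^{-3},\ |he_1-e_1|\le1/s\}.
\]
This set has Haar measure $\ga s^{-D}$, and its elements move $\bb$ by $O(1/L)$. By \eqref{haar},
\begin{equation}\label{nbhd}
\operatorname{Prob}(\mathcal Vl\Lambda_x)\ga\lambda^{-D}L^{-m}.
\end{equation}

We claim that
\begin{equation}\label{stable}
|\rho_{b,H}(x)|\la f(h\Lambda_x)\qquad\text{for all }h\in\mathcal Vl .
\end{equation}
The function $\rho_{b,H}$ is the convolution of $\rho_{b,H'}$ with a Schwartz density on $\cU_b$ of width $1/H$. So $|\rho_{b,H}(x)|$ is $\la$ the mean of $|\rho_{b,H'}(x-z/H)|$ over $z\in\cU_b$ with $|z|\le\Delta$.

For such $z$ write $hu_{-z}=u_{z'}P$ with $P$ block lower triangular, and put $z''=-z'\Pi_b$. Since $h$ moves the line $\RR\bb$ by $O(1/L)$, we have $|z'b|\la1/L$, and $P$ moves this line by $\la1/L$. Therefore
\[
h_z=a_Ju_{z''}hu_{-z}a_J^{-1}=u_{J(z'+z'')}\,a_JPa_J^{-1}
\]
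has norm $\la1$ and moves $\RR\bb$ by $\la1/L'$. So do its products with the small rotations that define $\widetilde\Psi$. Now \eqref{maj} gives
\[
|\rho_{b,H'}(x-z/H)|\la\widetilde\Psi(h_za_Ju_z\Lambda_x)=\widetilde\Psi(u_{Jz''}a_Jh\Lambda_x).
\]
On $|z|\le\Delta$, the map $z\mapsto z''$ is a $C^1$-small perturbation of a linear automorphism of $\cU_b$ that is bounded and has bounded inverse. Averaging over $z$ proves \eqref{stable}.

If $C_2$ is large, \eqref{mean} and \eqref{stable} show that $\mathcal Vl\Lambda_x$ lies in the event \eqref{cheb}. Call a box at scale $H$ exceptional if some pair $(\gamma,y)$ with exceptional $x=g_\gamma y$ is assigned to it. For such a pair, every lattice in $\mathcal Vl\Lambda_x$ has a basis $g=ha_Hu_{-x}\gamma$ of norm $\la1$ such that $[g^{-1}\bb]$ is within $\la1/L$ of the point of the box. A lattice has $\la1$ bases of norm $\la1$, so it arises in this way from $\la1$ boxes. By \eqref{cheb}, \eqref{nbhd} and \eqref{room}, the number of exceptional boxes is
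\[
\la L^m\lambda^{D+2m+4}J^{-m/2}L'^{\,2m}\la L^m/T^2 .
\]
Their total volume is thus $\la T^{-2}$. Take $\cE=M$ in the definition of $\mathfrak m$. By Cauchy--Schwarz and Lemma \ref{collision}, the exceptional points have measure
\[
\ll\sum_{B\text{ exceptional}}\mathfrak m(B)\la\big(T^{-2}\,\mathcal I(M)\big)^{1/2}\la1/Q .
\]
This proves Theorem \ref{major}. \qed

\end{document}
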